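\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremi}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{corollaryi}{Corollary}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\oA}{\overline{\mathcal A}}
\newcommand{\oV}{\overline V}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Density of isogeny factors]{Density of isogeny factors in moduli spaces of curves or abelian varieties in arbitrary characteristic}
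\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a subvariety of codimension $c$ of $\cA_g$ over an algebraically closed field of any characteristic, and let $B$ be an ordinary abelian variety of dimension at most $g-c$. We prove that the points of $V$ which have $B$ as an isogeny factor are Zariski dense in $V$. It follows that abelian varieties with an abelian subvariety of dimension $q$ are dense in every subvariety of codimension at most $g-q$. In positive characteristic both bounds are optimal for $g\geq 3$. We also prove that the curves whose jacobian has a given ordinary abelian threefold as an isogeny factor are dense in $\cM_g$.
\end{abstract}
\maketitle

\begin{center}
{\large \sc Introduction}
\end{center}
\medskip

Let $k$ be an algebraically closed field of characteristic $p\geq 0$. We write $\cA_g$ for the moduli space over $k$ of principally polarized abelian varieties ({\em ppav}) of dimension $g$, $\cM_g$ for that of smooth curves of genus $g$, and $\cH_g\subset\cM_g$ for the hyperelliptic locus. Subvarieties are irreducible and locally closed, and ``dense'' means Zariski dense. When $p=0$, every abelian variety is considered to be ordinary.

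For a subvariety $V$ of $\cA_g$, let $E_q(V)$ be the set of points of $V$ whose abelian variety has an abelian subvariety of dimension $q$. For an abelian variety $B$ over $k$, let $E_B(V)$ be the set of points whose abelian variety is isogenous to the product of $B$ and some other abelian variety. For $V\subset\cM_g$ we apply the same definitions to jacobians. The following question goes back to Colombo and Pirola \cite{CP}.

\begin{problem}
For which $V$ is $E_q(V)$ a dense subset of $V$?
\end{problem}

Over $\bC$ a good deal is known, even in the analytic topology. Colombo and Pirola prove the density of $E_q(\cM_g)$ for $q\leq 3$, and that of $E_1(V)$ for $V\subset\cM_g$ of codimension less than $g$. Izadi \cite{Iz} proves the density of $E_1(V)$ for $V$ of codimension at most $g$ in $\cM_g$ or $\cA_g$, and applies it to complete subvarieties. General density theorems for Hodge loci were later obtained in \cite{ES} and \cite{KU}, and a density argument of this kind is used in \cite{GMST} to find the maximal dimension of a complete subvariety of $\cA_g$. All these proofs rest on the openness of a map between real manifolds.

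In characteristic $p>0$ this method is not available and the results themselves change. Izadi shows in the appendix of \cite{Iz} that, for $g\geq 3$, no $E_q(V)$ is dense in the locus $V$ of $p$-rank zero, which has codimension $g$. On the positive side, Chai \cite{Ch} proves that every ordinary isogeny class is dense in $\cA_g$. Chai and Oort \cite{CO} and Maulik, Shankar and Tang \cite{MST1}, \cite{MST2} study intersections of generically ordinary curves with special divisors; see also \cite{AHS}. However, for $g\geq 3$ the components of $E_q(\cA_g)$ are not divisors.

We prove

\begin{theoremi}\label{thmA}
Let $V$ be a subvariety of codimension $c$ of $\cA_g$, and let $B$ be an ordinary abelian variety of dimension at most $g-c$. Then $E_B(V)$ is dense in $V$.
\end{theoremi}

There is no hypothesis on $p$, on the monodromy of $V$, or on its generic Newton polygon. The case $c=0$ is the density of ordinary isogeny classes, which we use. For $p>0$ the bound $g-c$ is optimal for every $c$: the locus of $p$-rank at most $g-c$ has codimension $c$ by \cite{NO}, and none of its points has an ordinary factor of dimension $g-c+1$.

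We deduce the exact range of codimensions in which density is automatic in positive characteristic.

\begin{corollaryi}\label{corq}
Suppose that $1\leq q\leq g/2$.
\begin{enumerate}
\item The set $E_q(V)$ is dense in every subvariety $V$ of $\cA_g$ of codimension at most $g-q$.
\item If $p>0$ and $g\geq 3$, there is a subvariety $V$ of $\cA_g$ of codimension $g-q+1$ in which $E_q(V)$ is not dense.
\end{enumerate}
\end{corollaryi}

In particular, for $q=1$, Izadi's counterexample has the smallest possible codimension. We also obtain

\begin{corollaryi}\label{corE}
Let $V$ be a subvariety of codimension $c<g$ of $\cA_g$. Then the points of $V$ isogenous to the product of $g-c$ prescribed ordinary elliptic curves and an abelian variety of dimension $c$ are dense in $V$. In particular, abelian varieties isogenous to products of elliptic curves are dense in every hypersurface of $\cA_g$.
\end{corollaryi}

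The locus of jacobians usually has too large a codimension for Theorem \ref{thmA}. The method applies to it nevertheless, and extends the theorem of Colombo and Pirola on $E_q(\cM_g)$ to all characteristics.

\begin{theoremi}\label{thmM}
Suppose that $g\geq 3$ and let $B$ be an ordinary abelian variety.
\begin{enumerate}
\item If $\dim B\leq 3$, then $E_B(\cM_g)$ is dense in $\cM_g$.
\item If $\dim B\leq 2$ and $p\neq 2$, then $E_B(\cH_g)$ is dense in $\cH_g$.
\end{enumerate}
\end{theoremi}

In \cite{CP} and \cite{Iz}, noncompleteness is deduced from density. We argue in the other direction. By a theorem of van der Geer \cite{vdG}, a complete subvariety of $\cA_h$ has codimension at least $h$ in every characteristic. We apply this to the abelian parts of the most degenerate members of $V$, and conclude that their remaining moduli satisfy few conditions. There is then enough freedom to split off a totally degenerate factor with generic moduli. The lifting step is modelled on the lifting of transverse tropical intersections (see \cite{OP}). For curves, the transversality needed turns out to be the infinitesimal rigidity of a framework.

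We do not treat arbitrary subvarieties of $\cM_g$ in positive characteristic, and we obtain no new bound on complete subvarieties of $\cM_g$. For subvarieties of $\cA_g$ of codimension exactly $g$ we have only the partial result of Section \ref{sectapp}.

\bigskip
\begin{center}
{\sc Notation}
\end{center}
\medskip

We fix an integer $n\geq 3$ invertible in $k$. We denote by $\cA_g'$ the moduli space of ppav's with symplectic level $n$ structure and by $\cU_g\lra\cA_g'$ its universal family. A ppav of dimension $q$ over an extension field of $k$ is called {\em generic} if its moduli point is the generic point of $\cA_q$.

For a lattice $X$ we put $X_\bQ=X\otimes\bQ$, and we regard symmetric bilinear forms on $X$ as linear forms on $S^2X_\bQ$. For a sublattice $W\subset X$, we let $W\cdot X_\bQ$ be the image of $W\otimes X_\bQ$ in $S^2X_\bQ$.

Let $R$ be a complete noetherian local domain containing $k$, with residue field $k$, and let $u_1,\dots,u_s$ be nonzero elements of its maximal ideal. By a {\em degeneration datum} $(P,X,z,\tau)$ over $(R,u)$ we mean
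\begin{itemize}
\item a principally polarized abelian scheme $P$ over $R$, with Poincar\'e bundle $\cL$,
\item a lattice $X$ and a homomorphism $z:X\lra P(R)$,
\item trivializations $\tau(a,b)$ of $(z(a),z(b))^*\cL^{-1}$ over $\Frac R$, symmetric and bimultiplicative in $a,b\in X$,
\end{itemize}
such that
\[
\tau(a,b)=u_1^{\rho_1(a,b)}\cdots u_s^{\rho_s(a,b)}\cdot(\text{a generator over }R).
\]
Here $\rho_1,\dots,\rho_s$ are integral positive semidefinite symmetric forms on $X$ whose sum is positive definite. We denote by
\[
N\subset S^2X_\bQ
\]
the common kernel of the $\rho_i$. It plays the role of the conormal space in \cite{Iz}. If $z(a)=0$, the rigidification of $\cL$ makes $\tau(a,b)$ an element of $\Frac R$.

When $R$ is normal, Mumford's construction associates to such a datum a ppav over $\Frac R$ of dimension $\dim P+\operatorname{rank}X$ (\cite{FC}, Chapter III). The construction commutes with products, and with local homomorphisms of normal base rings which kill no $u_i$. Restricting $z$ and $\tau$ to a sublattice of finite index changes the abelian variety by an isogeny.

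\section{The proofs}

We first give a criterion for the existence of a generic factor. We then verify it for curves and for abelian varieties. Generic factors suffice because of the following lemma.

\begin{lemma}\label{lemspec}
Let $V$ be a subvariety of $\cA_g$ or $\cM_g$. Suppose that every nonempty open subset $U$ of $V$ has a point, with values in an extension field of $k$, whose abelian variety is isogenous to a product $A_1\times A_2$ with $A_1$ generic of dimension $q$. Then $E_B(V)$ is dense in $V$ for every ordinary $B$ of dimension at most $q$.
\end{lemma}

\begin{proof}
After multiplying $B$ by ordinary elliptic curves and applying an isogeny, we may suppose that $B$ is a ppav of dimension $q$. The given point of $U$, the two factors and the isogeny are defined over a finitely generated $k$-algebra. Hence there is a variety $Y$ with a morphism to $U$ and a dominant morphism to $\cA_q$, such that the image in $\cA_q$ of each point of $Y$ is an isogeny factor of its image in $U$. The ppav's isogenous to $B$ are dense in $\cA_q$. This is the main theorem of \cite{Ch} if $p>0$, and is classical if $p=0$. So one of them is in the image of $Y$, and $E_B(U)$ is not empty.
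\end{proof}

\begin{proposition}\label{proplift}
Let $(P,X,z,\tau)$ be a degeneration datum over $(R,u)$, where $u_1,\dots,u_s$ is a system of parameters of $R$. Let $W\subset X$ be a sublattice of rank $q\geq 1$ such that
\[
z(W)=0\qquad\text{and}\qquad N\cap (W\cdot X_\bQ)=0.
\]
Then, for every nonzero $\phi\in R$, there is a local $k$-homomorphism from $R$ to a normal complete local domain $R'$ with the following properties.
\begin{enumerate}
\item The image of $\phi u_1\cdots u_s$ is not zero.
\item The ppav over $\Frac R'$ defined by the induced datum is isogenous to $A_1\times A_2$, with $A_1$ generic of dimension $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first change the parameters so that the periods involving $W$ become monomials. Choose a basis $w_1,\dots,w_q$ of $W$ and complete it by $w_{q+1},\dots,w_r\in X$ to a basis of $X_\bQ$. Let $\alpha$ and $\beta$ run over the pairs $(a,b)$ with $1\leq a\leq q$ and $a\leq b\leq r$. The corresponding products $w_aw_b$ form a basis of $W\cdot X_\bQ$. For $\alpha=(a,b)$ write
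\[
\tau(w_a,w_b)=\eta_\alpha\prod_i u_i^{m_{\alpha i}},\qquad m_{\alpha i}=\rho_i(w_a,w_b),\qquad \eta_\alpha\in R^\times .
\]
The hypothesis on $N$ says that the rows of the matrix $(m_{\alpha i})$ are linearly independent. So there are integers $n_{i\beta}$ and $M>0$ with $\sum_i m_{\alpha i}n_{i\beta}=M\delta_{\alpha\beta}$. Put $v_i=u_i^M\prod_\beta\eta_\beta^{n_{i\beta}}$. Then $\tau(w_a,w_b)^M=\prod_i v_i^{m_{\alpha i}}$. Multiply $M$ by the index of $\sum\bZ w_a$ in $X$, and raise the $v_i$ to the same power. By symmetry and bimultiplicativity we now have
\begin{equation}\label{eqmon}
\tau(Mw,x)=\prod_i v_i^{\rho_i(w,x)}\qquad\text{for all } w\in W,\ x\in X .
\end{equation}
The $v_i$ still form a system of parameters, so $R$ is finite over its subring $k[[v_1,\dots,v_s]]$. In particular, $\phi$ divides a nonzero power series $\phi_0\in k[[v]]$.

Next we choose a complement to $W$. Take positive integer weights $a_{11},\dots,a_{s1}$ for the $v_i$ such that $\phi_0$ has exactly one term of lowest weight. This is possible because only finitely many monomials of $\phi_0$ are minimal for divisibility. The form $Q_1=\sum_i a_{i1}\rho_i$ is positive definite. Let $W'\subset X$ be the orthogonal complement of $W$ for $Q_1$. Then $W\oplus W'$ has finite index in $X$ and
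\[
W\cdot X_\bQ=S^2W_\bQ\oplus(W_\bQ\otimes W'_\bQ).
\]
The $\rho_i$ span the dual of this space. Therefore every rational symmetric form on $W$ is the restriction of a rational combination of the $\rho_i$ which vanishes on $W\times W'$. Put $d=q(q+1)/2$, and choose such combinations $Q_j=\sum_i a_{ij}\rho_i$, for $2\leq j\leq d$, so that $Q_1,\dots,Q_d$ restrict to a basis of the symmetric forms on $W_\bQ$. After clearing denominators and adding large multiples of $Q_1$, we may suppose that all the $a_{ij}$ are positive integers.

Consider the local homomorphism
\[
k[[v_1,\dots,v_s]]\lra k[[y_1,\dots,y_d]],\qquad v_i\longmapsto\prod_j y_j^{a_{ij}}.
\]
Since $\Spec R\lra\Spec k[[v]]$ is finite and surjective, the ring $R\otimes_{k[[v]]}k[[y]]$ has a prime ideal lying over the zero ideal of $k[[y]]$. Let $R'$ be the normalization of the quotient by this prime. It is a complete local domain, finite over $k[[y]]$, and $R\lra R'$ is local. The $v_i$ have nonzero images in $R'$. So does $\phi_0$, whose image has exactly one term of lowest degree in $y_1$. This proves (1).

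Over $R'$, equation (\ref{eqmon}) becomes
\[
\tau(Mw,x)=\prod_j y_j^{Q_j(w,x)}.
\]
In particular $\tau(MW,W')=1$. As $z(MW)=0$, the restriction of the datum to $MW\oplus W'$ is the product of $(0,MW,0,\tau)$ and $(P,W',z,\tau)$. Hence our ppav is isogenous to the product $A_1\times A_2$ of the ppav's defined by these two data.

It remains to see that $A_1$ is generic. If it is not, then some nonzero Siegel modular form of degree $q$ over $k$ vanishes at $A_1$, because the Hodge line bundle is ample on the minimal compactification. The value of this form at $A_1$ is obtained by substituting the periods
\[
\tau(Mw_a,Mw_b)=\prod_j y_j^{MQ_j(w_a,w_b)},\qquad 1\leq a\leq b\leq q,
\]
in its Fourier expansion. By the choice of the $Q_j$, these $d$ monomials are multiplicatively independent. So distinct terms of the expansion give distinct monomials in $y$, and all the Fourier coefficients must vanish. This contradicts the $q$-expansion principle (see \cite{FC}, Chapter V, for these facts on modular forms).
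\end{proof}

We now turn to curves. Here the condition on $N$ comes from the following elementary rigidity statement. For the triangulated spheres used below, it is a simple instance of the infinitesimal rigidity of polyhedra studied by Dehn \cite{De}.

\begin{lemma}\label{lemrigid}
Let $G$ be a graph with vertices $0,\dots,g$. Suppose that $0,\dots,q$ are pairwise adjacent and that each vertex $j>q$ is adjacent to $q$ vertices $i<j$. Let $X=\bZ^{g+1}/\bZ(1,\dots,1)$, and let $N\subset S^2X_\bQ$ be the common kernel of the forms $(a_i-a_j)(b_i-b_j)$, where $ij$ runs over the edges of $G$. Then $N\cap(W\cdot X_\bQ)=0$ for some $W\subset X$ of rank $q$.
\end{lemma}

\begin{proof}
Choose points $x_0,\dots,x_g\in\bZ^q$, any $q+1$ of which are affinely independent. Their coordinates give independent elements $w_1,\dots,w_q$ of $X$; let $W$ be their span. Let $\xi=\sum w_ae_a$, with $e_a\in X_\bQ$, be an element of $N$. Representatives of $e_1,\dots,e_q$ give in the same way vectors $\dot x_0,\dots,\dot x_g\in\bQ^q$, and the condition $\xi\in N$ reads
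\[
\langle x_i-x_j,\dot x_i-\dot x_j\rangle=0\qquad\text{for every edge }ij.
\]
There is a unique affine map $x\mapsto Dx+b$ sending $x_i$ to $\dot x_i$ for $i\leq q$. The equations for the edges among $0,\dots,q$ show that $D$ is skew-symmetric. Suppose that $\dot x_i=Dx_i+b$ for all $i<j$. Then $\dot x_j-Dx_j-b$ is orthogonal to $q$ independent vectors $x_j-x_i$, so it is zero. By induction $e_a=\sum_{a'}D_{aa'}w_{a'}$ in $X_\bQ$, and hence $\xi=0$.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{thmM}:}
Let $\Gamma$ be a connected trivalent graph of genus $g$, and let $C$ be the stable curve with rational components and dual graph $\Gamma$. The universal deformation of $C$ has base $R=k[[u_e]]$, with one smoothing parameter for each edge $e$ of $\Gamma$. Its jacobian is given by a degeneration datum with $P=0$, $X=H_1(\Gamma,\bZ)$ and $\rho_e(a,b)=a_eb_e$, where $a_e$ is the coefficient of $e$ in the cycle $a$ (\cite{FC}, Chapter III, \S 8).

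For part (1), start from a tetrahedron and repeat $g-3$ times the operation of adding a vertex inside a face and joining it to the three vertices of that face. The resulting triangulation $G$ of the sphere satisfies the hypothesis of Lemma \ref{lemrigid} with $q=3$. Let $\Gamma$ be its dual graph. The boundaries of the $g+1$ faces of $\Gamma$ identify $H_1(\Gamma,\bZ)$ with $\bZ^{g+1}/\bZ(1,\dots,1)$, and the $\rho_e$ become the forms of Lemma \ref{lemrigid}. So Proposition \ref{proplift} applies with $q=3$.

The generic point of $\Spec R$ maps to the generic point of $\cM_g$. Hence, given a nonempty open set $U\subset\cM_g$, there is $\phi\neq 0$ such that the locus $\phi\prod u_e\neq 0$ maps into $U$. We conclude by Proposition \ref{proplift} and Lemma \ref{lemspec}.

For part (2), let $\Gamma$ be the ladder formed by two paths with $g-1$ vertices each, in which corresponding vertices are joined by a rung and the two end rungs are doubled. The curve $C$ has a hyperelliptic involution which exchanges the two paths. As $p\neq 2$, the locus where this involution deforms is smooth of dimension $2g-1$ and dominates $\cH_g$. It has one parameter for each of the $g+1$ rungs and one for each of the $g-2$ pairs of exchanged edges.

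A cycle is determined by its coefficients on the rungs, which have sum zero. Take as coordinates their partial sums $a_0=0,a_1,\dots,a_g$. Up to positive factors, the $2g-1$ forms are then $a_jb_j$ for $1\leq j\leq g$ and $(a_{j+1}-a_j)(b_{j+1}-b_j)$ for $1\leq j<g$. These are the forms of Lemma \ref{lemrigid}, with $q=2$, for the graph with edges $\{0,j\}$ and $\{j,j+1\}$. We conclude as before. \qed

\bigskip
For abelian varieties we use the toroidal compactifications of \cite{FC}, Chapter IV, Theorems 5.7 and 6.7. Let $\oA$ be a smooth projective toroidal compactification of $\cA_g'$ whose boundary has simple normal crossings. To each stratum $Z$, of codimension $s$, is attached a lattice $X$ of some rank $r$, together with linearly independent forms $\rho_1,\dots,\rho_s$ on $X$. Put
\[
h=g-r,\qquad t=\frac{r(r+1)}2-s=\dim N .
\]
For the open stratum, $r=s=0$. We need two properties.

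\begin{itemize}
\item[(T1)] There is a smooth affine morphism of relative dimension $t$ from $Z$ onto the abelian scheme $\Hom(X,\cU_h)$ over $\cA_h'$.
\item[(T2)] Let $x\in Z$ be a closed point and let $u_1,\dots,u_s$ be local equations of the boundary divisors at $x$. Over $\widehat\cO_{\oA,x}$, the universal abelian variety is given by a degeneration datum $(P,X,z,\tau)$ with forms $\rho_i$. The restriction of $(P,z)$ to $Z$ is the pair classified by the morphism of (T1).
\end{itemize}

Both properties persist when we blow up the closure of a stratum. Indeed, each new stratum is a torsor under a torus over an old one, and the old $u_i$ are units times monomials in the new ones.

The next lemma is due to Tevelev \cite{Te} for subvarieties of tori and to Ulirsch \cite{Ul} in general. We recall the argument.

\begin{lemma}\label{lemproper}
Let $Y$ be a subvariety of $\cA_g'$. After finitely many blow-ups of closures of strata, the closure of $Y$ meets every stratum of codimension $s$ in dimension at most $\dim Y-s$. This remains true after further such blow-ups.
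\end{lemma}

\begin{proof}
The last assertion holds because a new stratum of codimension $s$ has relative dimension $j$ over an old stratum of codimension $s+j$, for some $j\geq 0$.

Cover $\oA$ by finitely many open sets $U$ on which the strata are the inverse images of the orbits of $T=\mathbb G_m^l$ under a smooth map $u:U\lra\bA^l$. For $\lambda\in T$ put
\[
Y_\lambda=\{(y,\lambda u(y)^{-1}):y\in Y\cap U\}\subset U\times T.
\]
The closures of the $Y_\lambda$ in $\oA\times(\bP^1)^l$ define an equivariant morphism from $T$ to a Hilbert scheme. It extends to a toric variety $\Pi$ which is proper and birational over $\bA^l$. Any such $\Pi$ is dominated by a sequence of blow-ups of orbit closures \cite{DP}. So, after blowing up closures of strata of $\oA$, we may suppose that the inverse image of each $U$ is $\Pi\times_{\bA^l}U$ for a $\Pi$ as above.

Let $\cY$ be the closure of $\bigcup_\lambda\{\lambda\}\times Y_\lambda$ in $\Pi\times U\times T$. Its fibers over $\Pi$ have dimension at most $\dim Y$. So the part of $\cY$ over an orbit of codimension $s$ has dimension at most $\dim Y+l-s$. The automorphism $(\lambda,y,\mu)\mapsto(\mu^{-1}\lambda,y,\mu)$ preserves the inverse image of each orbit. It carries $\cY$ to the product of $T$ with the closure of $Y\cap U$ in $\Pi\times_{\bA^l}U$. This gives the required bound.
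\end{proof}

\begin{lemma}\label{lemW}
Let $X$ be a lattice of rank $r\geq q$, and let $P$ be an abelian variety over an algebraically closed field. Let $N\subset S^2X_\bQ$ be a subspace of dimension at most $r-q$, and let $F\subset\Hom(X,P)$ be a closed subvariety of codimension at most $r-q$. Then there is a sublattice $W\subset X$ of rank $q$ such that $N\cap(W\cdot X_\bQ)=0$ and the restriction map $F\lra\Hom(W,P)$ is surjective.
\end{lemma}

\begin{proof}
We show that each of the two conditions holds for the span of every $(w_1,\dots,w_q)\in X^q$ outside a proper Zariski closed subset of $X_\bQ^q$.

The first condition is open on linearly independent $q$-tuples, so it is enough to give one example. View the elements of $N$ as quadratic functions on the dual space $X_\bQ^*$. There are $\dim N$ points of $X_\bQ^*$ at which no nonzero element of $N$ vanishes simultaneously. Their common kernel in $X$ has rank at least $q$; take $W$ inside it. Every element of $W\cdot X_\bQ$ vanishes at the chosen points, so $N\cap(W\cdot X_\bQ)=0$.

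For the second condition we may suppose that $h=\dim P>0$. Let $\theta$ be an ample symmetric divisor class on $P$. For $a\in X$, let $\theta_a$ be its pullback under the evaluation at $a$, $\Hom(X,P)\lra P$. The class $\theta_a$ is nef and depends quadratically on $a$. If $e_1,\dots,e_r$ is a basis of $X$, then $L=\sum\theta_{e_i}$ is ample. We have $f:=\dim F\geq rh-(r-q)\geq qh$. The intersection number
\[
\Phi(w_1,\dots,w_q)=F\cdot\theta_{w_1}^h\cdots\theta_{w_q}^h\cdot L^{f-qh}
\]
is a polynomial in the $w_a$, and it vanishes if the map $F\lra P^q$ given by the $w_a$ is not surjective. So it is enough to show that $\Phi$ is not identically zero.

Since $F\cdot L^f>0$, we have $F\cdot\prod\theta_{e_i}^{f_i}>0$ for some exponents $f_i\leq h$ with sum $f$. As $\sum(h-f_i)\leq r-q$, at least $q$ of the exponents are equal to $h$. Then $\Phi$ is positive at $q$ of the corresponding basis vectors.
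\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{thmA}:}
Put $q=g-c$, which we may suppose to be positive. Open subsets of $V$ are again subvarieties of codimension $c$. So, by Lemma \ref{lemspec}, it is enough to find one point of $V$, over an extension field, with a generic factor of dimension $q$.

Replace $V$ by a component of its inverse image in $\cA_g'$, and let $V'$ be the complement of $V$ in its closure in $\cA_g'$. Choose $\oA$ so that the conclusion of Lemma \ref{lemproper} holds for $V$ and for each component of $V'$. Closures are now taken in $\oA$.

Among the strata which meet $\oV$, let $Z$ be one of maximal codimension $s$, with invariants $X,r,h,t$ as above. Let $S$ be an irreducible component of $\oV\cap Z$. By maximality, $S$ is complete. Since $Z$ is locally defined by $s$ equations, Lemma \ref{lemproper} gives
\[
\dim S=\dim V-s\qquad\text{and}\qquad S\not\subset\overline{V'} .
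\]
In particular, $S$ has codimension $c$ in $Z$.

The morphism $S\lra\Hom(X,\cU_h)$ given by (T1) is proper and affine, hence finite. Let $S_0$ be the image of $S$ in $\cA_h'$, and let $P_\eta$ be the abelian variety at a geometric generic point of $S_0$. Let $F\subset\Hom(X,P_\eta)$ be a component of the corresponding fiber of the image of $S$, and let $e$ be its codimension. Counting dimensions, we find
\[
c=t+e+\codim(S_0,\cA_h').
\]
Now $S_0$ is complete, so its codimension is at least $h$ by van der Geer's theorem \cite{vdG}. Therefore
\[
t+e\leq c-h=r-q .
\]
Lemma \ref{lemW} now gives a sublattice $W_0\subset X$ of rank $q$ such that $N\cap(W_0\cdot X_\bQ)=0$ and the morphism
\[
\pi:S\lra\Hom(W_0,\cU_h)|_{S_0}
\]
is dominant.

Let $S^\circ$ be a nonempty open subset of $S$ on which $\pi$ is flat, and which meets neither $\overline{V'}$ nor the other components of $\oV\cap Z$. The torsion points of the fibers of an abelian scheme are dense in its total space. So there are a closed point $x\in S^\circ$ and an integer $m>0$ with $m\pi(x)=0$. Put $W=mW_0$, and consider the datum of (T2) over $\widehat\cO_{\oV,x}$.

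The sections $z(w)$, $w\in W$, vanish at the closed point. Hence the condition $z(W)=0$ is defined by $qh$ elements $f_1,\dots,f_{qh}$ of the maximal ideal. On $S^\circ$, this condition defines the inverse image under the flat map $\pi$ of the $m$-torsion subscheme, which has codimension $qh$. It follows that
\[
u_1,\dots,u_s,f_1,\dots,f_{qh}
\]
is part of a system of parameters of $\widehat\cO_{\oV,x}$. Complete it to a system of parameters by further elements $f_j$. The quotient of $\widehat\cO_{\oV,x}$ by all the $f_j$ has dimension $s$. Let $R$ be a quotient of this ring which is a domain of dimension $s$.

The $u_i$ form a system of parameters of $R$, and $z(W)=0$ over $R$. So Proposition \ref{proplift} applies, with $\phi=1$, and gives a morphism $\Spec R'\lra\oV$. The generic point maps into $\cA_g'$, because the $u_i$ are nonzero in $R'$. It does not map into $V'$, because the closed point maps to $x\notin\overline{V'}$. So it is a point of $V$, and its abelian variety has a generic factor of dimension $q$. \qed

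\bigskip
\noindent{\bf Proof of Corollary \ref{corq}:}
Part (1) is Theorem \ref{thmA} applied to any ordinary $B$ of dimension $q$.

For part (2) we adapt the argument in the appendix of \cite{Iz}. Put $c=g-q+1$, so that $c\geq 3$ and $c>q$. Consider the Newton polygon with slopes $0$ and $1$, each of multiplicity $q-1$, and slopes $1/c$ and $1-1/c$, each of multiplicity $c$. By \cite{Oo}, the locus of ppav's with exactly this polygon is nonempty and locally closed of pure codimension $c$. Let $V$ be one of its components.

Up to isogeny, the $p$-divisible group at a point of $V$ is the sum of an ordinary group of dimension $q-1$ and two simple groups of height $c$. These two groups are dual to each other, and they are not isogenous since $c\geq 3$. The $p$-divisible group of an abelian subvariety is isogenous to its dual, so it contains both of them or neither. An abelian subvariety therefore has dimension at least $c$ or at most $q-1$. Hence $E_q(V)$ is empty. \qed

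\bigskip
\noindent{\bf Proof of Corollary \ref{corE}:}
Apply Theorem \ref{thmA} to the product $B$ of the prescribed curves. If $c=1$, the remaining factor is also an elliptic curve. \qed

\section{Appendix: a remark on codimension $g$}
\label{sectapp}

Over $\bC$, Izadi gains one codimension by combining linear algebra with the positivity of the polarization. The counterexample of $p$-rank zero is complete, so it does not degenerate at all. At the opposite extreme Izadi's argument survives in characteristic $p$, provided that it is applied to the space $N$ at the boundary instead of the conormal space.

\begin{proposition}
Suppose that $g\geq 3$. Let $V$ be a subvariety of codimension $g$ of $\cA_g$ whose closure in the minimal compactification contains the zero-dimensional cusp. Then $E_B(V)$ is dense in $V$ for every ordinary elliptic curve $B$.
\end{proposition}

\begin{proof}
We proceed as in the proof of Theorem \ref{thmA}. By hypothesis, $\oV$ meets a stratum with $r=g$. Take $Z$ of maximal codimension among such strata. The strata in its closure also have $r=g$, so a component $S$ of $\oV\cap Z$ is complete. As $h=0$, the stratum $Z$ is affine. Hence $S$ is a point and $\dim N=t=g$. The condition $z(W)=0$ is automatic, so it is enough to find a nonzero $w\in X$ with $N\cap(w\cdot X_\bQ)=0$.

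Suppose that there is none. The failure of this condition is Zariski closed in $w$, so $N_\bC$ meets $w\cdot X_\bC$ nontrivially for every nonzero $w\in X_\bC$. Proposition 1.5 of \cite{Iz} shows that, for $g\geq 3$, a subspace of $S^2\bC^g$ of dimension at most $g$ with this property is of the form $w_0\cdot\bC^g$ with $w_0\neq 0$. In particular $w_0\overline{w}_0\in N_\bC$. This is impossible, because $\sum\rho_i$ is positive definite.
\end{proof}

\end{document}
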